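\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\MM}{\mathfrak{M}}
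\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Interpolation by rational curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complete intersection over a number field $k$, in a number of variables exceeding an explicit bound that is singly exponential in the degree. We prove that a morphism from a finite subscheme of $\PP^1$ to $X$ extends to $\PP^1$ over $k$ if and only if it extends over every completion of $k$. The bound depends neither on $k$ nor on the subscheme, so the theorem determines the obstruction to weak approximation for $X$ over $k(t)$.

The proof applies the circle method to polynomial solutions lying near a comb. The number of equations is unbounded. We compensate for this by obtaining a separate saving from each pivot degree of an approximate multiplication kernel, and by proving a sharp mean value estimate for the density of that kernel.
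\end{abstract}

\tableofcontents

\section{Introduction}

Koll\'ar, Miyaoka and Mori \cite{KMM} showed that any finite set of points on a smooth projective rationally connected variety over $\C$ lies on a single rational curve. Jets can be prescribed too, and Hassett and Tschinkel \cite{HT} proved this in families, as weak approximation at places of good reduction. There are versions over local fields due to Koll\'ar \cite{Kol99,Kol04} and Hu \cite{Hu}, and over large finite fields due to Koll\'ar and Szab\'o \cite{KS}. These arguments produce a parameter space of curves that is geometrically irreducible or has a smooth rational point in its boundary. Over a number field, neither property supplies a curve.

The circle method is a natural substitute. Over $\mathbb{F}_q(t)$ it treats rational curves of all degrees at once, as in the work of Browning and Vishe \cite{BV}. Over a number field, however, a curve of degree $E$ on a hypersurface of degree $d$ is a solution of $dE+1$ equations, and the general theorems on systems of forms \cite{Birch,Skinner,BHB,FM} require the dimension to grow with $E$. They therefore give only a bounded amount of interpolation on a fixed variety. The closest earlier result that we know is due to Zhang \cite{Zhang}, who joins suitable pairs of general rational points on a complete intersection by conics, in dimensions so large that $p$-adic solubility is automatic. In this paper we treat arbitrarily many closed points and jets on a fixed variety, with no generality assumption and with $p$-adic obstructions allowed.

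To state the result, let $k$ be a number field and let $X\subset\PP^{n-1}_k$ be a smooth complete intersection of forms $F_1,\ldots,F_c$ of degrees $d_1,\ldots,d_c\ge2$. Let $\mathcal D$ be the set of distinct degrees, and assume that
\begin{equation}\label{eq:n}
n\ge c\prod_{\delta\in\mathcal D}c^3(2\delta)^62^\delta .
\end{equation}
Recall that two points are \emph{$R$-equivalent} over a field if a chain of rational curves over that field joins them. A morphism $g\colon\PP^1\to X$ is \emph{free} if $g^*T_X$ is globally generated, and \emph{very free} if $g^*T_X$ is ample.

\begin{thm}\label{thm:main}
Assume \eqref{eq:n}. Let $Z\subset\PP^1_k$ be a non-empty finite subscheme and $\varphi\colon Z\to X$ a morphism. The following are equivalent.
\begin{enumerate}
\item $\varphi$ extends to a very free morphism $\PP^1_k\to X$.
\item For every place $v$ of $k$, $\varphi$ extends to a morphism $\PP^1_{k_v}\to X_{k_v}$.
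\item For every place $v$ of $k$, there is a point $x_v\in X(k_v)$ that is $R$-equivalent to $\varphi(z)$ over $k_v(z)$ for every point $z$ of $Z_{k_v}$.
\end{enumerate}
\end{thm}

For a hypersurface of degree $d$, the hypothesis reads $n\ge(2d)^62^d$. This is within a polynomial factor of Birch's range for rational points, and we have not tried to optimize that factor.

Since $X$ is smooth and proper, it satisfies weak approximation over $K(t)$ exactly when every morphism to $X$ from a finite subscheme of $\PP^1_K$ extends to $\PP^1_K$. Theorem \ref{thm:main} thus describes the closure of $X(k(t))$ in the product of its local points.

\begin{cor}\label{cor:main}
Assume \eqref{eq:n}.
\begin{enumerate}
\item If $X$ satisfies weak approximation over every $k_v(t)$, then it does so over $k(t)$.
\item Points $x_1,\ldots,x_r\in X(k)$ lie in the image of $\PP^1(k)$ under a single very free morphism if and only if they are $R$-equivalent over every $k_v$. In particular, $X(k)/R$ injects into the finite set $\prod_vX(k_v)/R$.
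\end{enumerate}
\end{cor}

Part (ii) is the number field counterpart, for these varieties, of \cite[Theorem 23]{Kol04}. It also answers for them the finiteness question of \cite[Section 5]{Kol04} and \cite[Question 10.12]{CT}. Zhang \cite{Zhang} had shown, in sufficiently large dimension, that finitely many classes meet a certain dense open subset.

The proof runs as follows. Let $\pi(t)$ be the equation of $Z$. We expand the unknown curve in powers of $\pi$ and let the coefficient of $\pi^u$ have size $T^u$. As $T\to\infty$, the equations degenerate to those of a comb with one tooth at each point of $Z$. Deformation theory provides such combs over every $k_v$.

The main task is a minor arc estimate whose saving grows with the number of equations. For this we use a technique of Hase-Liu \cite[Section 4]{HL}: measure a frequency by the kernel of its multiplication pairing, and attach a separate copy of the gradient equations to each pivot degree in a residue class. In \cite{HL} the ground field is finite, the kernel is a vector space, and the outcome is a codimension bound. Here the kernel is only a Bohr set. We separate the pivots by a differencing argument akin to Lovett's inequalities for analytic rank \cite{Lovett}, and we extract a saving from each by multiplying by a random integer. Prescribing the curve on $Z$ also creates equations of lower degree, which may be very degenerate. We handle these using only the smoothness of $X$.

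\begin{rem}
The local conditions cannot be dropped in any dimension. Put $Q=x_2^2+\cdots+x_n^2$. A small smooth perturbation of $(Q-x_1^2)(Q-4x_1^2)=0$ through $(1:1:0:\cdots:0)$ and $(1:2:0:\cdots:0)$ has these points on different real components.

In very large dimension, the real places give the only obstruction. Joining two points by at most two lines amounts to finding a non-trivial zero of $\sum(2d_i-1)$ forms, which is possible over every $p$-adic field once $n$ is large in terms of $d_1,\ldots,d_c$ \cite{Wooley}. Over $\R$, the $R$-equivalence classes are the connected components \cite[Corollary 1.7]{Kol99}. For such $n$, therefore, $X$ satisfies weak approximation over $k(t)$ as soon as $X(k_v)$ is non-empty and connected for each real $v$.
\end{rem}

\section{The equations and their kernels}\label{sec:setup}

In this section we set up the system of equations, state the Hasse principle that we need for it, and define the quantity that controls its exponential sum. We assume \eqref{eq:n} throughout. Let $\oo$ be the ring of integers of $k$, put $m=[k:\Q]$ and $d=\max d_i$, and take the $F_i$ to have coefficients in $\oo$. Let $\hat X\subset\A^n\setminus\{0\}$ be the punctured cone over $X$.

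Let $\pi\in\oo[t]$ be monic of degree $N\ge1$. Fix $e\ge1$ and $e'\ge N$, and put $E=Ne+e'$. For $p\ge1$, let $V_p\subset\oo[t]$ consist of the polynomials of degree at most $pE$, and let
\[
M_p=\{(j,u)\colon0\le j<N,\ 0\le u<pe\}\cup\{(j,pe)\colon0\le j\le pe'\}.
\]
For $\nu=(j,u)$, put $[\nu]=t^j\pi^u$ and $\deg\nu=j+Nu$, and call $w(\nu)=u$ the \emph{weight} of $\nu$. The $[\nu]$ with $\nu\in M_p$ are monic, one of each degree, so they form a basis of $V_p$. For $u\le pe$, those of weight at least $u$ span the multiples of $\pi^u$. We write $h_\nu$ for the coordinates of $h\in V_p$.

Let $x\in\oo[t]^n$ have degree less than $N$ and define a point of $\hat X(k[t]/(\pi))$. Write
\[
g=x+\sum_{\lambda\in M_1,\ w(\lambda)\ge1}a_\lambda[\lambda]=x+\sum_{u=1}^ea_u(t)\pi^u,
\qquad
F_i(g)=\sum_{\nu\in M_{d_i},\ w(\nu)\ge1}f_{i,\nu}(a)[\nu],
\]
where $a_\lambda$ is a vector of $n$ variables of weight $w(\lambda)$. Thus $\deg a_u<N$ for $u<e$, and $\deg a_e\le e'$. The polynomial $f_{i,\nu}$ has weighted degree at most $w(\nu)$. Let $f^0_{i,\nu}$ be its part of weighted degree exactly $w(\nu)$. The system $f^0$ consists of the coefficients of
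\begin{equation}\label{eq:f0}
\tau^s\text{ in }F_i\Bigl(x+\sum_ua_u\tau^u\Bigr)\bmod\pi\quad(0<s<d_ie),
\qquad\text{and of}\qquad F_i(a_e(t)).
\end{equation}
A zero of a system is \emph{nonsingular} if the rank of the Jacobian there equals the number of equations. Finally, put
\[
u_\delta=\prod_{\delta'\in\mathcal D,\ \delta'>\delta}2\delta',\qquad
H_i=d_iu_{d_i},\qquad
H=\max_iH_i=\frac12\prod_{\delta\in\mathcal D}2\delta .
\]
Note that $H\ge d$, and that $u_\delta\ge2H_i$ whenever $d_i>\delta$.

\begin{prop}\label{prop:hasse}
Suppose that $e\ge2H$ and that $f^0$ has a nonsingular zero over every $k_v$. Then, after multiplying $x$ by a suitable positive integer, $f$ has a nonsingular zero over $\oo$.
\end{prop}

The proof ends in Section \ref{sec:main}, and we assume $e\ge2H$ until then.

Fix a $\Z$-basis of $\oo$, with typical element $\omega$, and let $|\cdot|$ be the corresponding sup norm on $k\otimes\R$. Let $\TT=(k\otimes\R)/\mathfrak d^{-1}$ with its Haar probability measure, where $\mathfrak d$ is the different. For $\xi\in\TT$, put $\psi(\xi)=\exp(2\pi\sqrt{-1}\Tr\xi)$ and $\|\xi\|=\max_\omega\|\Tr(\omega\xi)\|_{\R/\Z}$. Then $\|z\xi\|\ll|z|\|\xi\|$ for $z\in\oo$. For an integer $l\ge0$,
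\begin{equation}\label{eq:lift}
\|l\xi\|=l\|\xi\|\quad\text{if }l\|\xi\|\le1/2.
\end{equation}
By induction on $l$, it follows that for $Y\ge1$,
\begin{equation}\label{eq:lift2}
\|l\xi\|\le b\le1/6\text{ for all }0\le l\le Y\quad\Longrightarrow\quad\|\xi\|\le2b/Y.
\end{equation}
The same statements hold in $\R/\Z$.

Let $T$ be a large integer. Implied constants may depend on all the fixed data, including $\pi,e,e'$, but not on $T$ or on the frequencies. We write $A\lesssim B$ if $A\ll_\varepsilon T^\varepsilon B$ for all $\varepsilon>0$. We use the divisor bound in the following form: a non-zero element of $\oo$ of size $T^{O(1)}$ has $\lesssim1$ divisors of size $T^{O(1)}$.

For $h\in V_p$, put $|h|_T=\max T^{-w(\nu)}|h_\nu|$. Since $[\nu][\nu']$ is a bounded combination of basis elements of weight at least $w(\nu)+w(\nu')$, we have $|hh'|_T\ll|h|_T|h'|_T$ for the product $V_p\times V_{p'}\to V_{p+p'}$.

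Write $T^{-1}\circ a=(T^{-w(\lambda)}a_\lambda)$. Let $\Omega_0$ be the sum of the weights of all the variables, and let $\Omega$ be the sum of the weights of all the equations. Fix a smooth compactly supported function $W\ge0$. A point $\alpha=(\alpha_{i,\nu})$ with coordinates in $\TT$ gives functionals $\alpha_i(h)=\sum_\nu\alpha_{i,\nu}h_\nu$ on the multiples of $\pi$ in $V_{d_i}$. Define
\[
S(\alpha)=T^{-m\Omega_0}\sum_aW(T^{-1}\circ a)\,\psi\Bigl(\sum_i\alpha_i(F_i(g))\Bigr),
\]
where $a$ has coordinates in $\oo$. Then $S(\alpha)\ll1$ and
\begin{equation}\label{eq:orth}
\sum_{f(a)=0}W(T^{-1}\circ a)=T^{m\Omega_0}\int S(\alpha)\,d\alpha .
\end{equation}
We call $\alpha_{i,\nu}$ an \emph{interior} frequency if $w(\nu)\ge H_i$, and a \emph{boundary} frequency otherwise.

Say that a random element of $\oo$ has \emph{scale} $P\ge1$ if it is the difference of two independent uniform elements of $\{|z|\le P\}$. Given a matrix $\beta=(\beta_{\mu\lambda})$ over $\TT$, with scales $P_\mu$ for its rows and $Q_\lambda$ for its columns, put
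\[
\theta(\beta)=\EE\,\psi\Bigl(\sum\beta_{\mu\lambda}h_\mu y_\lambda\Bigr)\in(0,1],
\]
where the $h_\mu$ and $y_\lambda$ are independent and have these scales. The \emph{left kernel} of $\beta$ is
\[
\Bigl\{h\colon|h_\mu|\le P_\mu\text{ for all }\mu,\ \Bigl\|\sum_\mu\beta_{\mu\lambda}h_\mu\Bigr\|\le Q_\lambda^{-1}\text{ for all }\lambda\Bigr\},
\]
and the \emph{right kernel} is defined symmetrically.

\begin{defn}
For $\delta\in\mathcal D$, the \emph{columns} are the $\lambda\in M_1$ of weight at least $u_\delta$, and the \emph{rows} are the $\mu\in M_{\delta-1}$ of weight at least $(\delta-1)u_\delta$. An index of weight $w$ has scale $T^w$. If $d_i=\delta$, let $\beta_i$ be the matrix $(\alpha_i([\mu][\lambda]))$. Put $\theta_i=\theta(\beta_i)$ and $\vartheta=\min_i\theta_i$.
\end{defn}

These quantities depend only on the interior frequencies. The number $\log(1/\theta_i)$ plays the part of the multiplication rank of \cite{HL}.

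\section{Preliminary estimates}

A \emph{box} is a set $B=\{z\in\Z^s\colon|z_j|\le P_j\}$ with $s=O(1)$ and $1\le P_j\le T^{O(1)}$. A \emph{Bohr set} $A\subset B$ is cut out by $O(1)$ conditions $\|\ell(z)\|\le1/Y$, where $\ell\colon\Z^s\to\TT$ is additive and $1\le Y\le T^{O(1)}$. Its \emph{dilate} $A_\eta$ is obtained by multiplying every $P_j$ and every $1/Y$ by $\eta$. We write $\dens A=\#A/\#B$, and we put
\[
D_Y(\xi)=\prod_\omega\min\bigl(1,(Y\|\Tr(\omega\xi)\|)^{-1}\bigr).
\]
The next lemma collects some standard pigeonhole arguments.

\begin{lem}\label{lem:bohr}
Let $A,A'\subset B$ be Bohr sets.
\begin{enumerate}
\item For $0<\eta\le1$, we have $\#A_\eta\gg\eta^{O(1)}\#A$. In particular, dilation by a constant changes $\#A$ by a bounded factor.
\item Let $\phi$ be an additive map sending a box $B'$ into $B_{O(1)}$. For any subset $U\subset B$, there are $\gg\dens(U)\#B'$ points $z\in B'_2$ with $\phi(z)\in U-U$. In particular, the conditions of $A$, composed with $\phi$, cut out a subset of $B'$ of density $\gg\dens A$.
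\item We have $\dens(A\cap A')\gg\dens(A)\dens(A')$.
\item The average over $z\in B$ of $\prod D_Y(\ell(z))$, with one factor for each condition of $A$, is $\lesssim\dens A$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), cut the range of each coordinate of $z$ and of each $\ell(z)$ into $O(1/\eta)$ intervals, and take differences in the most populous cell. For (ii), averaging over $z_0\in B_{O(1)}$ gives a $z_0$ such that $z_0+\phi(z)\in U$ for $\gg\dens(U)\#B'$ points $z\in B'$. Take differences, and use (i) for the last assertion. For (iii), some translate of $A'$ meets $A$ in $\gg\#A\#A'/\#B$ points, and we again take differences and use (i). For (iv), cut each copy of $\TT$ into cells of side about $1/Y$. By differencing and (i), each choice of cells accounts for $O(\#A)$ points. Summing over the cells costs a power of $\log T$.
\end{proof}

\begin{lem}\label{lem:pair}
Let $\beta$ be a matrix of bounded size over $\TT$, with scales at most $T^{O(1)}$.
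\begin{enumerate}
\item For any characters $\chi,\chi'$, we have $|\EE\,\chi(h)\chi'(y)\psi(\sum\beta_{\mu\lambda}h_\mu y_\lambda)|\le\theta(\beta)$. Consequently $\theta(\beta)\le\theta(\beta')$ for every submatrix $\beta'$.
\item If $K$ is either kernel of $\beta$, then $\dens K\ll\theta(\beta)\lesssim\dens K$.
\end{enumerate}
\end{lem}

\begin{proof}
The laws of $h$ and $y$ have non-negative Fourier transforms. Averaging over $y$ first lets us discard $\chi$, and then averaging over $h$ first lets us discard $\chi'$. For a submatrix, condition on the remaining variables. This proves (i).

The law of scale $P$ is supported on $|z|\le2P$. Its values are $O(P^{-m})$, and they are $\gg P^{-m}$ on $|z|\le P$. Its Fourier transform is $O(D_P(\xi))$, and is at least $1/2$ when $P\|\xi\|$ is small enough. So (ii) follows from Lemma \ref{lem:bohr}(i) and (iv).
\end{proof}

We will twice use the following form of summation by parts.

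\begin{lem}\label{lem:shift}
Let $G(a)=W(T^{-1}\circ a)\psi(\Phi(a))$, where $\Phi$ takes values in $\TT$. Let $y$ be an integral vector with $|T^{-1}\circ y|\ll\eta\le1$. Suppose that, whenever $|T^{-1}\circ a|\ll1$, we can write
\[
\Phi(a+jy)=\Phi(a)+\sum_{p=1}^d\xi_pj^p\quad(j\in\Z),\qquad\text{with }\|\xi_p\|\ll\eta^p.
\]
Then $\sum_aG(a)\chi(a)\ll_J\eta^JT^{m\Omega_0}$ for every $J$ and every character $\chi$ with $\operatorname{Re}\chi(y)\le1/2$. The same holds if we fix some coordinates of $a$ at which $y$ vanishes.
\end{lem}

\begin{proof}
The function $j\mapsto G(a+jy)$ extends to a smooth function on $[0,J]$ whose $J$th derivative is $O(\eta^J)$. So the $J$th difference of $G$ in the direction $y$ is $O(\eta^J)$, and it is supported on $O(T^{m\Omega_0})$ points. Replacing $G$ by this difference multiplies the sum by a factor of modulus $|1-\chi(y)|^J\ge1$.
\end{proof}

The next estimate says that $\theta_i$ is rarely large. It is essential that the exponent $2\delta^3$ does not depend on $N$, $e$ or $e'$.

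\begin{lem}\label{lem:mean}
Let $d_i=\delta$. Integrating over the interior frequencies $\alpha_{i,\nu}$, we have
\[
\int\theta_i^{2\delta^3}\lesssim\prod_{\nu\in M_\delta,\ w(\nu)\ge H_i}T^{-mw(\nu)}.
\]
\end{lem}

\begin{proof}
For interior $\nu$, put $\lambda=\lfloor\nu/\delta\rfloor$, rounding both coordinates, and put $\mu=\nu-\lambda$. Since $e'\ge N$, the index $\lambda$ is a column and $\mu$ is a row. Moreover,
\begin{equation}\label{eq:split}
[\mu][\lambda]=[\nu],\qquad w(\mu)\ge w(\lambda)\ge w(\nu)/(2\delta).
\end{equation}
Let $\theta^\nu$ be the value of $\theta$ on the submatrix of $\beta_i$ with rows of degree at most $\deg\mu$ and columns of degree at most $\deg\lambda$. Its corner entry is $\alpha_{i,\nu}$, and its other entries involve only frequencies of smaller degree.

Let $\nu^-$ be the interior index preceding $\nu$, in order of degree, in its class modulo $\delta\Z^2$. Put $\theta^{\nu^-}=1$ if there is none. The submatrix for $\nu^-$ avoids row $\mu$ and column $\lambda$. Conditioning on $h_\mu$ and $y_\lambda$ and using Lemma \ref{lem:pair}(i), we get
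\[
\theta^\nu=\theta^{\nu^-}\sum_{z\in\oo}c_z\psi(\alpha_{i,\nu}z),\qquad|c_z|\le\operatorname{Prob}(h_\mu y_\lambda=z),
\]
where $c_z$ does not depend on $\alpha_{i,\nu}$. Now $|c_0|^{2\delta}\ll T^{-mw(\nu)}$ by \eqref{eq:split}. The divisor bound gives $|c_z|\lesssim T^{-mw(\nu)}$ for $z\ne0$. Since $\sum|c_z|\le1$, Parseval's identity yields
\begin{equation}\label{eq:onestep}
\int(\theta^\nu)^{2\delta}\,d\alpha_{i,\nu}\lesssim T^{-mw(\nu)}(\theta^{\nu^-})^{2\delta}.
\end{equation}
By Lemma \ref{lem:pair}(i), $\theta_i^{2\delta^3}$ is at most the product of $(\theta^\nu)^{2\delta}$ over the last elements $\nu$ of the classes, of which there are at most $\delta^2$. Integrate the frequencies in decreasing order of degree. At each stage just one factor depends on the variable being integrated, and \eqref{eq:onestep} applies.
\end{proof}

\section{Bounding the exponential sum}

This section proves the following pointwise estimate.

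\begin{prop}\label{prop:point}
For every $\alpha$, we have $|S(\alpha)|\lesssim\vartheta^{4c^2H^3}$.
\end{prop}

\begin{proof}
We treat one degree at a time. Steps 1--4 bound a sum in which $\delta$ is the highest degree present, and Step 5 reduces to that case.

Fix $\delta\in\mathcal D$. Let $I=\{i\colon d_i=\delta\}$, $r=\#I$ and $n'=n-c$. Fix the variables of weight less than $u_\delta$. The remaining variables are the coordinates of a vector $y\in V_1^n$ divisible by $\pi^{u_\delta}$. Let $B$ be the box of multiples $h\in V_1$ of $\pi^{u_\delta}$ with $|h|_T\le1$. For a constant $C_0$, let $\Sigma$ be the average over $y\in B_{C_0}^n$ of
\[
\chi(y)\,\psi\Bigl(\sum_{d_i\le\delta}\alpha_i(F_i(g))\Bigr),
\]
where $\chi$ is any character. We claim that, uniformly in $\chi$ and in the fixed variables,
\begin{equation}\label{eq:claim}
|\Sigma|\lesssim\theta_i^{n'/b_\delta}\quad(i\in I),\qquad\text{where }b_\delta=2^{\delta-1}(\delta-1)^2(2\delta-3)c(c+1).
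\end{equation}

\step{1. Weyl differencing.}
For $i\in I$ and $1\le l\le n$, let $\Gamma_{i,l}$ be the symmetric $(\delta-1)$-linear form with $\Gamma_{i,l}(z,\ldots,z)=(\delta-1)!\,\partial_lF_i(z)$. Put $\Gamma_l=(\Gamma_{i,l})_{i\in I}$. The part of the phase of degree $\delta$ in $y$ is $\sum_{i\in I}\alpha_i(F_i(y))$. Difference $\delta-1$ times and sum the resulting geometric series, as in \cite[Section 2]{Birch}. By Lemma \ref{lem:bohr}(iv) and (i), this gives
\begin{equation}\label{eq:weyl}
|\Sigma|^{2^{\delta-1}}\lesssim\pp,
\end{equation}
where $\pp$ is the proportion of $\mathbf y=(y_1,\ldots,y_{\delta-1})\in(B^n)^{\delta-1}$ such that
\begin{equation}\label{eq:event}
\Bigl\|\sum_{i\in I}\alpha_i\bigl([\lambda]\Gamma_{i,l}(\mathbf y)\bigr)\Bigr\|\le T^{-w(\lambda)}\quad\text{for all $l$ and all columns $\lambda$.}
\end{equation}
When all but one of the $y_p$ are fixed, these conditions define a Bohr set.

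Let $K(C)$ be the set of tuples $(h_i)_{i\in I}$ in the $\oo$-span of the rows such that $|h_i|_T\le C$ and $\|\sum_i\alpha_i([\lambda]h_i)\|\le CT^{-w(\lambda)}$ for all columns $\lambda$. Then \eqref{eq:event} implies that $\Gamma_l(\mathbf y)\in K(C)$ for a constant $C$. For a row $\mu$, let $K_\mu(C)\subset\oo^r$ be the set of coefficients of $[\mu]$ in elements of $K(C)$ of degree at most $\deg\mu$. Put
\[
\kappa_\mu(C)=T^{-mrw(\mu)}\#K_\mu(C)\ll1.
\]
The rows for which $\kappa_\mu$ is small are the analogues of pivots. Note that $K_\mu(C)\pm K_\mu(C')\subset K_\mu(C+C')$.

Choose a lift of degree at most $\deg\mu$ for each element of each $K_\mu(C)$. The sums formed from one lift for every $\mu$ are distinct and lie in $K(O(C))$. Since $K(1)$ is the left kernel of a matrix containing each $\beta_i$ with $i\in I$, Lemmas \ref{lem:bohr}(i) and \ref{lem:pair} give
\begin{equation}\label{eq:kappa}
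\prod_\mu\kappa_\mu(C)\ll_C\theta_i\qquad(i\in I).
\end{equation}

\step{2. Separating the pivots.}
Split each row $\mu=(j,u)$ as the sum of the $\delta-1$ indices
\[
\mu_p=\Bigl(\Bigl\lfloor\frac{j+p-1}{\delta-1}\Bigr\rfloor,\Bigl\lfloor\frac{u+p-1}{\delta-1}\Bigr\rfloor\Bigr),\qquad1\le p\le\delta-1.
\]
These are columns, because $e'\ge N$. Let $\pp_\mu$ be the proportion of tuples $\mathbf b=(b_p)$, with $b_p\in\oo^n$ and $|b_p|\le T^{w(\mu_p)}$, such that $\Gamma_l(\mathbf b)\in K_\mu(C)$ for all $l$. We show that, for each class $\mathcal C$ of rows modulo $(\delta-1)\Z^2$,
\begin{equation}\label{eq:product}
\pp\ll\prod_{\mu\in\mathcal C}\pp_\mu.
\end{equation}

Define $\pp^{\le}(\mu)$ like $\pp$, but as a proportion of the tuples with $\deg y_p\le\deg\mu_p$ for all $p$. Define $\pp^{<}(\mu)$ in the same way with strict inequalities. Suppose that $\mathbf y$ is counted by $\pp^{\le}(\mu)$, and let $b_p$ be the coefficient of $[\mu_p]$ in $y_p$. Then $\Gamma_l(\mathbf y)$ has degree at most $\deg\mu$, and its coefficient of $[\mu]$ is $\Gamma_l(\mathbf b)$. So $\mathbf b$ is counted by $\pp_\mu$.

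Now fix $\mathbf b$. For given $y_2,\ldots,y_{\delta-1}$, the difference of two admissible values of $y_1$ has degree less than $\deg\mu_1$ and satisfies the same conditions with the bounds doubled. By Lemma \ref{lem:bohr}(i), we may therefore replace $b_1$ by $0$ at the cost of a constant factor in the count. Repeating this for each $p$ gives
\[
\pp^{\le}(\mu)\ll\pp_\mu\,\pp^{<}(\mu).
\]
If $\mu'$ is in the class of $\mu$ and has smaller degree, then $\mu'_p=\mu_p-(\mu-\mu')/(\delta-1)$ has smaller degree than $\mu_p$ for every $p$. Lemma \ref{lem:bohr}(ii), applied to each $y_p$ in turn, gives $\pp^{<}(\mu)\ll\pp^{\le}(\mu')$, and likewise $\pp\ll\pp^{\le}(\mu)$. Descending through $\mathcal C$ proves \eqref{eq:product}.

\step{3. A codimension bound.}
Let $G$ be a non-trivial $k$-linear combination of the $F_i$ with $i\in I$. We may use $G$ in place of one of the equations of $X$. By smoothness and Euler's identity, the cone $\{\nabla G=0\}$ meets the zero set of the other $c-1$ equations only at the origin. So it has dimension at most $c-1$. Intersecting with the diagonal, we see that the polarizations of $\partial_1G,\ldots,\partial_nG$ cut out a cone of codimension at least $n'$ in $\A^{n(\delta-1)}$.

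This cone has bounded degree. It therefore contains a proportion $O(P^{-n'})$ of any product of finite subsets of $k$ that each have at least $P$ elements, uniformly in $G$. For sets of equal size this is the usual B\'ezout bound, and the general case follows by averaging over subsets.

\step{4. The saving from one pivot.}
Put $C_1=2^{\delta-1}C$ and $\kappa=\kappa_\mu(rC_1)$. We show that
\begin{equation}\label{eq:pivot}
\pp_\mu\lesssim\kappa^{n'/((2\delta-3)r(r+1))}.
\end{equation}
Write $w=w(\mu)$ and $w_p=w(\mu_p)$. The $w_p$ are positive and differ by at most one, so $w_p\ge w/(2\delta-3)$. Fix $\varepsilon>0$ and define $Y$ by $Y^{mr(r+1)}=T^{-\varepsilon}/\kappa$. If $Y\le1$, the trivial bound suffices. Otherwise $Y=T^{\rho w}$ with $0<\rho<1$, because $\kappa\ge T^{-mrw}$.

Choose non-zero $\zeta_p\in\oo$ with $|\zeta_p|\le T^{(1-\rho)w_p}$ independently and uniformly, and put $\zeta=\prod\zeta_p$. Apply Lemma \ref{lem:bohr}(ii) to $z\mapsto\zeta_pz$ for each $p$ in turn. For every choice of the $\zeta_p$, it shows that $\pp_\mu$ is at most a constant times the proportion of tuples $\mathbf z$ with $|z_p|\le2T^{\rho w_p}$ such that
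\begin{equation}\label{eq:zeta}
\zeta\,\Gamma_l(\mathbf z)\in K_\mu(C_1)\quad\text{for all }l.
\end{equation}
The vectors $\Gamma_l(\mathbf z)$ lie in a fixed set $U\subset\oo^r$ of size $O(Y^{mr})$. Call $h\in U$ \emph{popular} if $\zeta h\in K_\mu(C_1)$ with probability at least $1/(2\#U)$.

By the divisor bound, a popular $h\ne0$ has $\gtrsim T^{mw}Y^{-m(r+1)}$ distinct multiples in $K_\mu(C_1)$. If there were $r$ popular vectors independent over $k$, then adding their multiples would give $\kappa\gtrsim Y^{-mr(r+1)}=T^\varepsilon\kappa$. This is false for large $T$. So the popular vectors lie in a hyperplane of $k^r$.

By the union bound, we can choose $\zeta$ so that every $h\in U$ with $\zeta h\in K_\mu(C_1)$ is popular. Then \eqref{eq:zeta} places $\mathbf z$ on one of the cones of Step 3. Hence $\pp_\mu\ll Y^{-mn'/(2\delta-3)}$, which proves \eqref{eq:pivot}.

Multiply \eqref{eq:product} over the classes, of which there are at most $(\delta-1)^2$. Together with \eqref{eq:pivot}, \eqref{eq:kappa} and \eqref{eq:weyl}, this proves \eqref{eq:claim}.

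\step{5. Removing the forms of higher degree.}
Let $\vartheta_>$ be the minimum of the $\theta_i$ with $d_i>\delta$, or $1$ if there are none. For each such $i$, we first show that
\[
\mathcal Y_i=\{y\in B\colon\|\alpha_i(y[\mu])\|\le T^{-w(\mu)}\text{ for all }\mu\in M_{d_i-1}\}
\]
has density $\gtrsim\theta_i^3$. The conditions with $w(\mu)\ge H_i$ define the right kernel of a submatrix of $\beta_i$, which has density $\gtrsim\theta_i$. By Lemmas \ref{lem:bohr}(iii) and \ref{lem:pair}(ii), it suffices to show that the remaining matrix, indexed by $w(\mu)<H_i$ and $w(\lambda)\ge u_\delta$, has a left kernel of density $\gtrsim\theta_i^2$.

Let $h$ range over the span of these $[\mu]$, with $|h|_T\le1$, and let $\eta_0$ be a small constant. By Lemma \ref{lem:bohr}, for a proportion $\gtrsim\theta_i^2$ of $h$, both $\pi^{H_i}h$ and $T^{H_i}\pi^{H_i}h$ lie in the $\eta_0$-dilate of the left kernel of $\beta_i$. If $w(\lambda)\ge u_\delta\ge2H_i$, then $[\lambda]/\pi^{H_i}$ is a bounded combination of columns for $d_i$ of weight at least $w(\lambda)-H_i$. For such $h$, the element $\xi=\alpha_i(h[\lambda])$ therefore satisfies
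\[
\|\xi\|,\ \|T^{H_i}\xi\|\ll\eta_0T^{H_i-w(\lambda)}\le\eta_0T^{-H_i}.
\]
By \eqref{eq:lift}, we get $\|\xi\|\le T^{-w(\lambda)}$, as required.

Now let $\eta=T^{-\varepsilon}$ and let $\mathcal Y$ be the $\eta$-dilate of $B\cap\bigcap_{d_i>\delta}\mathcal Y_i$. Then $\#\mathcal Y\gg T^{-O(\varepsilon)}\vartheta_>^{3c}\#B$. Regard
\[
G=W(T^{-1}\circ a)\,\psi\Bigl(\sum_{d_i>\delta}\alpha_i(F_i(g))\Bigr)
\]
as a function of the variables that we have not fixed. For $y\in\mathcal Y$ and a standard basis vector $\mathbf e_l$, Taylor expansion gives
\[
F_i(g+jy\mathbf e_l)-F_i(g)=\sum_{p\ge1}j^pyh_p,\qquad h_p\in V_{d_i-1},\quad|h_p|_T\ll\eta^{p-1}.
\]
So Lemma \ref{lem:shift} applies to the shift $y\mathbf e_l$. It shows that $\widehat G(\chi)\ll1$ unless $\operatorname{Re}\chi(y\mathbf e_l)\ge1/2$ for all $y\in\mathcal Y$ and all $l$. By Parseval's identity for the indicator of $\mathcal Y$, these exceptional characters have measure at most $(4/\#\mathcal Y)^n$. Cauchy--Schwarz and Parseval then give
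\[
\|\widehat G\|_1\ll1+(\#B/\#\mathcal Y)^{n/2}\ll T^{O(\varepsilon)}\vartheta_>^{-2cn'},
\]
since $3n\le4n'$. Expand $G$ in characters on a box $B_{C_0}^n$ containing its support, apply \eqref{eq:claim}, and sum over the fixed variables. We obtain
\begin{equation}\label{eq:level}
|S(\alpha)|\lesssim\vartheta_>^{-2cn'}\theta_i^{n'/b_\delta}\qquad(d_i=\delta).
\end{equation}

\step{6. Descending through the degrees.}
Write $|S(\alpha)|=s^{n'}$, so that $s\ll1$. For $d_i=d$, \eqref{eq:level} gives $\theta_i\gtrsim s^{b_d}$. If $\vartheta_>\gtrsim s^A$ with $A\ge1$, it gives $\theta_i\gtrsim s^{3cb_\delta A}$ for $d_i=\delta$. Hence $\vartheta\gtrsim s^A$ with $A=(3c)^{-1}\prod_\delta3cb_\delta$. Since $3cb_\delta\le c^3(2\delta)^32^\delta$, the hypothesis \eqref{eq:n} gives $4c^2H^3A\le n/6\le n'$. The proposition follows.
\end{proof}

\section{Controlling the boundary frequencies}

Proposition \ref{prop:point} does not involve the boundary frequencies, and their number grows with $N$. We now show that, once the interior frequencies are fixed, the boundary frequencies are confined to a small set.

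Fix a small $\varepsilon>0$ and put $\eta=T^{-\varepsilon}$. Call $\alpha$ \emph{negligible} if $|S(\alpha)|\le T^{-m\Omega-1}$. Call a pair $(j,s)$ \emph{admissible} for $i$ if
\[
j\ge0,\qquad1\le s\le(d_i-1)e+H,\qquad j+Ns\le(d_i-1)E+NH.
\]
Let $\mathcal Q$ be the set of $q\in\oo[t]$ of degree less than $N$, with coefficients of size at most $\eta^HT$, such that
\[
\|\alpha_i(qt^j\pi^s)\|\le\eta^HT^{1-s}\quad\text{for all $i$ and all admissible $(j,s)$ with $s\ge H_i$.}
\]
These products lie in $V_{d_i}$ because $e>H$. The set $\mathcal Q$ depends only on the interior frequencies, and it serves as a set of common denominators for them.

\begin{lem}\label{lem:Q}
We have $\#\mathcal Q\gg T^{mN-O(\varepsilon)}\vartheta^{2cH}$.
\end{lem}

\begin{proof}
Fix $i$ and put $u=u_{d_i}$. Let $q$ have degree less than $N$ and coefficients of size at most $T$. Consider the elements $T^bq\pi^l$ with $l\in\{u,H\}$ and $0\le b<l$, of which there are at most $2H$. By Lemmas \ref{lem:bohr} and \ref{lem:pair}, they all lie in the $\frac12$-dilate of the right kernel of $\beta_i$ for a proportion $\gtrsim\theta_i^{2H}$ of $q$. Every row $\mu$ has positive weight, so repeated use of \eqref{eq:lift} gives
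\[
\|\alpha_i(q\pi^l[\mu])\|\le T^{1-l-w(\mu)}\qquad(l\in\{u,H\}).
\]
Let $(j,s)$ be admissible. If $s\ge2H$, then $t^j\pi^{s-H}$ is a bounded combination of rows of weight at least $s-H$, so $\|\alpha_i(qt^j\pi^s)\|\ll T^{1-s}$. If $H_i\le s<2H$, then, modulo $\pi^{2H}$, the polynomial $t^j\pi^s$ is $\pi^u$ times a bounded combination of rows of weight between $s-u$ and $2H-u-1$. The multiple of $\pi^{2H}$ is covered by the first case, so the same bound holds. Now intersect over $i$ and dilate, using Lemma \ref{lem:bohr}(iii) and (i).
\end{proof}

\begin{lem}\label{lem:boundary}
There is a fixed integer $\Delta\ge1$ with the following property. If $T$ is large and $\alpha$ is not negligible, then
\[
\|\alpha_i(\Delta q\pi^w)\|\ll\eta T^{1-w}\qquad\text{for all }q\in\mathcal Q,\text{ all }i,\text{ and }1\le w<H_i.
\]
\end{lem}

\begin{proof}
The Jacobian matrix of the $F_i$ at $x$ is surjective over $k[t]/(\pi)$. So there is an integer $\Delta_0\ge1$ such that, for each $i_0$, each $\omega$ and each $j<N$, some $z\in\oo[t]^n$ of degree less than $N$ satisfies
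\begin{equation}\label{eq:dual}
\nabla F_{i_0}(x)\cdot z\equiv\Delta_0\omega t^j,\qquad\nabla F_i(x)\cdot z\equiv0\quad(i\ne i_0)\pmod\pi.
\end{equation}
We prove by descending induction on $w=H,\ldots,1$ that
\begin{equation}\label{eq:induct}
\|\alpha_i(\Delta_0^{H-w}qt^j\pi^s)\|\ll\eta^wT^{1-s}\quad\text{for all $i$ and all admissible $(j,s)$ with $s\ge w$.}
\end{equation}
The case $w=H$ holds by definition, and the case $w=1$ gives the lemma.

Assume \eqref{eq:induct} for $w+1$, and put $q'=\Delta_0^{H-w-1}q$. Take $z$ as in \eqref{eq:dual} and an integer $0\le l\le\eta^{-w}T^{w-1}$. The vector $y=lq'\pi^wz$ lies in $V_1^n$ and has $|y|_T\ll\eta$. For $|g|_T\ll1$, we have
\[
F_i(g+jy)-F_i(g)-j\nabla F_i(x)\cdot y=\sum_{p\ge1}j^p\,y\cdot h_p,
\]
where $h_p\in V_{d_i-1}^n$ is divisible by $\pi$ and $|h_p|_T\ll\eta^{p-1}$. Expand $h_p$ in the $[\mu]$, all of which have $w(\mu)\ge1$. The induction hypothesis gives
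\[
\|\alpha_i(y\cdot h_p)\|\ll\sum_\mu l\cdot\eta^{p-1}T^{w(\mu)}\cdot\eta^{w+1}T^{1-w-w(\mu)}\ll\eta^p.
\]
We may thus apply Lemma \ref{lem:shift} to $S(\alpha)$, with $\chi(a)=\psi(\sum_i\alpha_i(\nabla F_i(x)\cdot(g-x)))$. Since $\alpha$ is not negligible, $\operatorname{Re}\chi(y)>1/2$ for every $l$ in our range. By \eqref{eq:lift2},
\[
\Bigl\|\Tr\sum_i\alpha_i\bigl(q'\pi^w\nabla F_i(x)\cdot z\bigr)\Bigr\|\ll\eta^wT^{1-w}.
\]
Insert \eqref{eq:dual}, and bound the multiples of $\pi^{w+1}$ by the induction hypothesis. As $i_0$ and $\omega$ vary, we obtain \eqref{eq:induct} for $s=w$ and $j<N$. All other cases follow from these and the induction hypothesis.
\end{proof}

Let $\MM(Y)$ be the set of $\alpha=\varrho+(T^{-w(\nu)}\xi_{i,\nu})$, where $\varrho$ is a torsion point of order at most $Y$ and $\xi$ is a vector over $k\otimes\R$ with $|\xi|\le Y$. These are our major arcs.

\begin{prop}\label{prop:minor}
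For every $\sigma>0$, there is a $\kappa>0$ such that
\[
\int_{\alpha\notin\MM(T^\sigma)}|S(\alpha)|\,d\alpha\ll T^{-m\Omega-\kappa}.
\]
\end{prop}

\begin{proof}
Let $\kappa$ be small, and let $\varepsilon$ be small in terms of $\kappa$. We may discard the negligible $\alpha$.

First consider the region $\vartheta\le T^{-2\kappa}$. Fix the interior frequencies, an index $i$, and a weight $1\le w<H_i$. The $(\#\mathcal Q)^w$ sums $q^*=\sum_{b<w}T^bq_b$ with $q_b\in\mathcal Q$ are distinct. By Lemma \ref{lem:boundary}, they all satisfy $\operatorname{Re}\psi(\alpha_i(\Delta q^*\pi^w))\ge1/2$. By Parseval's identity, this confines the $N$ frequencies $\alpha_{i,\nu}$ of weight $w$ to a set of measure at most $4(\#\mathcal Q)^{-w}$. Since $\sum_i\sum_{w<H_i}w\le cH^2/2$, Lemma \ref{lem:Q} confines the boundary frequencies to a set of measure
\[
\ll T^{O(\varepsilon)}\vartheta^{-c^2H^3}\prod_{\text{boundary }(i,\nu)}T^{-mw(\nu)}.
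\]
As $3c^2H^3\ge2cd^3+1$, in our region we have
\[
\vartheta^{4c^2H^3}\vartheta^{-c^2H^3}\le T^{-2\kappa}\prod_i\theta_i^{2d_i^3}.
\]
By Proposition \ref{prop:point} and Lemma \ref{lem:mean}, the region contributes $O(T^{-m\Omega-2\kappa+O(\varepsilon)})$.

It remains to show that a non-negligible $\alpha$ with $\vartheta>T^{-2\kappa}$ lies in $\MM(T^{O(\kappa)})$. An interior frequency $\xi=\alpha_{i,\nu}$ is the entry of $\beta_i$ given by \eqref{eq:split}. Apply Lemma \ref{lem:pair} to this entry and restrict to $\Z\subset\oo$ by Lemma \ref{lem:bohr}. We find $\gg T^{w(\lambda)-3\kappa}$ integers $y$ with
\[
0<y\le\tfrac12T^{w(\lambda)},\qquad\|y\xi\|\le\tfrac12T^{-w(\mu)}.
\]
Two of them differ by an integer $0<l\ll T^{3\kappa}$, and one of them satisfies $y\gg T^{w(\lambda)-3\kappa}$. Since $y\|l\xi\|\le1/2$, \eqref{eq:lift} gives $y\|l\xi\|=\|ly\xi\|\le l\|y\xi\|$. Hence $\|l\xi\|\ll T^{6\kappa-w(\nu)}$.

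Multiplying these denominators, we get a positive integer $l_0\le Y=T^{O(\kappa)}$ with $\|l_0\alpha_{i,\nu}\|\le YT^{-w(\nu)}$ for all interior frequencies. It follows that $ll_0t^j\in\mathcal Q$ for $j<N$ and $0\le l\le\eta^{H+1}T/Y$. Lemma \ref{lem:boundary} and \eqref{eq:lift2} now give $\|\Delta l_0\alpha_{i,\nu}\|\ll\eta^{-H}YT^{-w(\nu)}$ for the boundary frequencies. So $\alpha\in\MM(T^{O(\kappa)})$.
\end{proof}

\section{Computing the main term}\label{sec:main}

\begin{proof}[Proof of Proposition \ref{prop:hasse}]
Choose $W$ to be positive at a nonsingular zero of $f^0$ over $k\otimes\R$, and to be supported where the Jacobian of $f^0$ has full rank. For a torsion point $\varrho$ of order $l$, let $A(\varrho)$ be the average of $\psi(\varrho\cdot f(a))$ over $a$ modulo $l$. Put
\[
J(\xi)=\int W(z)\psi(\xi\cdot f^0(z))\,dz,
\]
where $\oo$ has covolume one. Split $a$ into residue classes and compare Riemann sums with integrals. On $\MM(Y)$, with $Y\le T^{1/4}$, this gives
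\[
S\bigl(\varrho+(T^{-w(\nu)}\xi_{i,\nu})\bigr)=A(\varrho)J(\xi)+O(Y^2/T).
\]
The terms of $f-f^0$ contribute only $O(Y/T)$ here. The arcs are disjoint and have total measure $\ll Y^{O(1)}T^{-m\Omega}$. Fix $\sigma>0$ so small that the integrated error is $O(T^{-m\Omega-1/2})$ whenever $Y\ll T^\sigma$.

Given a large $Y$, take $T=\lfloor Y^{1/\sigma}\rfloor$ and apply Proposition \ref{prop:minor} on $\MM(2Y)\setminus\MM(Y)$. It shows that the part of $\sum_\varrho\int|A(\varrho)J(\xi)|\,d\xi$ with $Y<\max(\operatorname{ord}\varrho,|\xi|)\le2Y$ is bounded by a negative power of $Y$. Since $A(0)=1$ and $J(0)>0$, both $\mathfrak S=\sum A(\varrho)$ and $\mathfrak J=\int J(\xi)\,d\xi$ converge absolutely. By \eqref{eq:orth} and Proposition \ref{prop:minor},
\begin{equation}\label{eq:asy}
\sum_{f(a)=0}W(T^{-1}\circ a)=(\mathfrak S\mathfrak J+o(1))\,T^{m(\Omega_0-\Omega)}.
\end{equation}

The function $J$ is the Fourier transform of the pushforward of $W\,dz$ by $f^0$. As $J$ is integrable, this pushforward has a continuous density, whose value at $0$ is $\mathfrak J$. The implicit function theorem gives $\mathfrak J>0$.

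By the Chinese remainder theorem, $\mathfrak S$ is the absolutely convergent product of the usual densities $\mathfrak S_p$ of zeros of $f$ over $\oo\otimes\Z_p$. In particular, $\mathfrak S_p>0$ outside a finite set $\mathcal P$ of primes. For $p\in\mathcal P$, observe that
\begin{equation}\label{eq:deform}
s^{w(\nu)}f_{i,\nu}(s^{-1}\circ a)\text{ is a polynomial in $(s,a)$ that equals $f^0_{i,\nu}(a)$ at $s=0$.}
\end{equation}
By the implicit function theorem, a nonsingular zero of $f^0$ over a local field therefore gives a nonsingular zero of $f$. Choose one over $k\otimes\Q_p$ for each $p\in\mathcal P$. Let $D$ be a product of powers of primes in $\mathcal P$ that clears their denominators, and replace $x$ by $Dx$.

The zeros of the new system are $D$ times those of the old. So $\mathfrak S_p$ is unchanged for $p\notin\mathcal P$, and it is positive for $p\in\mathcal P$ by Hensel's lemma. Thus \eqref{eq:asy}, applied to the new system, has a positive main term. For large $T$, the zeros that it counts are nonsingular, by \eqref{eq:deform} and the choice of $W$.
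\end{proof}

\section{Constructing combs}

We now interpret the nonsingular zeros of $f$ and $f^0$. The constructions are versions of the comb smoothing in \cite{KMM,Kol99,HT}, carried out on the cone $\hat X$.

Let $K\supset k$ be a field. Suppose that $g\in K[t]^n$ defines a morphism $\PP^1\to X$ of degree $b\ge1$, with no base points when viewed as a tuple of sections of $\OO(b)$. Let $\mathcal E_g$ be the kernel of the surjection $\OO(b)^n\to\bigoplus\OO(d_ib)$ given by the Jacobian of the $F_i$. There is an exact sequence
\[
0\to\OO\xrightarrow{\ g\ }\mathcal E_g\to g^*T_X\to0.
\]
Call $g$ \emph{$s$-regular} if every summand of $\mathcal E_g$ has degree at least $s-1$, or equivalently if $H^1(\mathcal E_g(-s))=0$. Composing $g$ with a polynomial of degree $p$ multiplies the degrees of these summands by $p$.

A morphism is $1$-regular exactly when it is free, and $2$-regular exactly when it is very free. The only point to check is that $\mathcal E_g$ has no trivial summand when $g$ is very free. The two homogeneous partial derivatives of $g$ are sections of $\mathcal E_g(-1)$. Any map $\mathcal E_g\to\OO$ kills them, so by Euler's identity it kills $g$. It then factors through the ample bundle $g^*T_X$, and is zero.

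Put $L_K=K[t]/(\pi)$. The systems $f$ and $f^0$ make sense over $K$ for any $x\in\hat X(L_K)$, any $e\ge1$ and any $e'\ge N$.

\begin{defn}
Let $x,y\in\hat X(L_K)$. A \emph{handle} of degree $b\ge N$ through $y$ is an $N$-regular $h\in K[t]^n$ of degree $b$ with $h\equiv y\bmod\pi$. A \emph{tooth} of degree $e$ from $x$ to $y$ is a common zero
\[
\gamma=x+\cdots+y\tau^e\in L_K[\tau]^n
\]
of the $F_i$ whose reduction to each residue field of $L_K$ is $1$-regular of degree $e$.
\end{defn}

\begin{lem}\label{lem:comb}\leavevmode
\begin{enumerate}
\item The nonsingular zeros of $f$ are the handles of degree $E$ through $x$.
\item A tooth of degree $e$ from $x$ to $y$ and a handle of degree $e'$ through $y$ give a nonsingular zero of $f^0$. If $K$ is a local field, they also give a handle of degree $Ne+e'$ through $x$.
\item The degree of a tooth may be multiplied by any $p\ge1$, and that of a handle by any $p>N$, without changing $x$ or $y$. A tooth of degree $e$ from $x$ to $y$ gives one from $\zeta x$ to $\zeta\xi^ey$, for any $\zeta,\xi\in L_K^\times$.
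\item Let $y\in\hat X(K)$. A very free morphism of degree $b$ over $K$ sending $0$ to $[y]$ gives a handle of degree $Nb$ through $y$.
\item Let $x\in\hat X(L_K)$ and $y\in\hat X(K)$. Suppose that over each residue field of $L_K$ there is a very free morphism, of degree dividing $e$, that sends $0$ to $[x]$ and $\infty$ to $[y]$. Then there is a tooth of degree $e$ from $x$ to $\xi y$ for some $\xi\in L_K^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
The Jacobian of $f$ is the map on global sections induced by $\OO(E-N)^n\to\bigoplus\OO(d_iE-N)$. If it is onto, then so is this map of sheaves. Since every $\nabla F_i$ vanishes at $0$, the tuple $g$ then has no base points. For $g$ without base points, the cokernel on global sections is $H^1(\mathcal E_g(-N))$. This proves (i).

For (ii), let $a_1,\ldots,a_{e-1}$ be the middle coefficients of the tooth and let $a_e$ be the handle. This solves \eqref{eq:f0}. By $1$-regularity and Nakayama's lemma, first-order variations of the tooth that fix $x$ produce arbitrary variations of the coefficients of $\tau,\ldots,\tau^{d_ie}$ modulo $\pi$. Variations of the handle by multiples of $\pi$ leave these unchanged, and they vary the $F_i(a_e)$ by arbitrary multiples of $\pi$ of the allowed degree. So the zero is nonsingular. The last assertion follows from \eqref{eq:deform} and (i).

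For (iii), use $\gamma(\tau^p)$, $h(t+t^{p-N}\pi(t))$ and $\zeta\gamma(\xi\tau)$. For (iv), represent the morphism by $g$ with $g(0)=y$, and use $g(\pi(t))$.

For (v), substitute a power of $\tau$ and rescale to obtain a $2$-regular solution over each residue field, starting at $x$ and ending at a multiple of $y$. Lift these multipliers to $\xi\in L_K^\times$. With both ends fixed, $2$-regularity says that the equations for the middle coefficients have surjective Jacobian. So the solution lifts through the nilradical of $L_K$.
\end{proof}

\section{Completing the proofs}

The variety $X$ is Fano of dimension at least $3$, so it is rationally connected \cite[Chapter V]{Kol96}. We use the following results.

\begin{itemize}
\item Over a local field, the $R$-equivalence classes on $X$ are open and finite in number \cite[Corollary 1.5]{Kol99}. Any finite set of $R$-equivalent points lies on a smooth very free rational curve defined over that field \cite[Theorem 23]{Kol04}.
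\item Over any field containing $k$, and for any finite reduced subscheme of $X$, there is a non-empty, smooth, geometrically irreducible variety parametrizing smooth very free rational curves of a fixed degree that contain the subscheme \cite[Theorem 16]{KS}.
\item For all but finitely many $v$, $R$-equivalence on $X(k_v)$ is trivial \cite[Corollary 9]{KS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (i) implies (ii). Taking $x_v$ to be the image of a point of $\PP^1(k_v)$ shows that (ii) implies (iii). Assume (iii). Since $X$ is smooth, we may thicken $Z$ and assume that it has degree $N\ge2$. After a change of coordinate, $Z$ is defined by a monic $\pi\in\oo[t]$. Put $L=L_k$ and $L_v=L_{k_v}$, and lift $\varphi$ to a point $x\in\hat X(L)$.

We will find $\zeta\in L^\times$ such that over every $k_v$ there are a tooth starting at $\zeta x$ and a handle through its other end, with degrees bounded independently of $v$.

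\step{1. At almost all places, every $\zeta$ works.}
The lines through the generic point of $X$ are free \cite[II.3.11]{Kol96}, so the scheme parametrizing them is smooth. It is cut out by $\sum d_i<n-2$ equations in $\PP^{n-2}$, so it is non-empty and geometrically connected. Apply \cite[Theorem 16]{KS} over $k(X)$ to the union of the generic point and the reduced image of $Z$. Taking the product of these two parameter spaces and spreading out gives a geometrically irreducible $k$-variety. Its points give triples $(y,C,\Lambda)$, where $y\in X\setminus\varphi(Z)$, the curve $C$ is smooth, rational and very free of a fixed degree $b$ and passes through $y$ and the points of $\varphi(Z)$, and $\Lambda$ is a free line through $y$.

By the Lang--Weil estimate and Hensel's lemma, such a triple exists over $k_v$ for all $v$ outside a finite set $\mathcal S$, which we take to contain the archimedean places. Fix $v\notin\mathcal S$ and lift $y$ to $\hat X(k_v)$. By Lemma \ref{lem:comb}(iv), there is a handle of degree $Nb$ through $y$. By the implicit function theorem, there is also one through every $y'\in\hat X(k_v)$ near $y$. Choose such a $y'$ above a point of $\Lambda$ other than $[y]$.

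For every $\xi\in L_v^\times$, the vector $\xi y+y'\tau$ is a tooth of degree one. So Lemma \ref{lem:comb}(ii) gives a handle of degree $N+Nb$ through $\xi y$. On the other hand, for any $\zeta\in L^\times$, Lemma \ref{lem:comb}(v) applied to $C$ gives a tooth of degree $b$ from $\zeta x$ to some $\xi y$.

\step{2. Choosing $\zeta$.}
Let $v\in\mathcal S$. Since $R$-equivalence classes are open, we may assume that $x_v\notin\varphi(Z)$. Lift $x_v$ to $y_v\in\hat X(k_v)$. Apply \cite[Theorem 23]{Kol04} over $k_v$ and over each residue field of $L_v$. By Lemma \ref{lem:comb}(iii)--(v), we obtain a handle through $y_v$ and a tooth of some degree $e_v$ from $\zeta_vx$ to $y_v$, where $\zeta_v\in L_v^\times$.

The $e_v$th powers form an open subgroup of $L_v^\times$. By weak approximation in $L$, there is a $\zeta\in L^\times$ such that $\zeta/\zeta_v$ is an $e_v$th power for every $v\in\mathcal S$. Lemma \ref{lem:comb}(iii) then gives a tooth from $\zeta x$ to $y_v$.

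\step{3. The global curve.}
Only finitely many degrees of teeth and handles have occurred. By Lemma \ref{lem:comb}(iii), we may arrange that all the teeth have the same degree $e\ge2H$ and all the handles have the same degree $e'\ge N$. Replace $x$ by an integer multiple of $\zeta x$ with coefficients in $\oo$, and scale the teeth and handles accordingly.

By Lemma \ref{lem:comb}(ii), $f^0$ has a nonsingular zero over every $k_v$. Proposition \ref{prop:hasse} and Lemma \ref{lem:comb}(i) give a handle over $k$ through a positive integer multiple of $x$. This handle is a morphism $\PP^1_k\to X$ extending $\varphi$. It is very free because it is $N$-regular and $N\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) follows from the implication (ii)$\Rightarrow$(i) of Theorem \ref{thm:main}. For part (ii), take $Z$ to be $r$ rational points, mapped to $x_1,\ldots,x_r$, and use $x_v=x_1$ in condition (iii). The product $\prod_vX(k_v)/R$ is finite by the results recalled at the start of this section.
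\end{proof}

\end{document}
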